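\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ver}{\mathsf{Ver}}

\title{Mixed-State Quantum One-Wayness without\\ Pure-State Generators or One-Way Puzzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A one-way state generator (OWSG) may output pure or mixed states, and it has remained open whether the two versions are equivalent when verification is efficient. We construct a classical oracle relative to which efficiently verifiable mixed-state OWSGs exist, while pure-state OWSGs and one-way puzzles do not. Security holds against uniform quantum adversaries with polynomially many copies of the state and polynomially many adaptive superposition queries. The separation is sharp in the rank of the output. Relative to our oracle, OWSGs exist for every efficiently computable superpolynomial rank bound, and for no polynomial one. The secure generator is a prepare-and-measure scheme based on conjugate coding. Its analysis combines the locking of classical information in quantum states with an inversion oracle whose answers depend only weakly on any single key.
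\end{abstract}

\section{Introduction}
\label{sec:intro}

Classical one-wayness can be formulated in many ways without changing the underlying assumption. The quantum picture is less unified. A recent review by Nikolopoulos~\cite{Nik26} arranges pseudorandom state generators (PRSGs)~\cite{JLS18}, one-way state generators (OWSGs)~\cite{MY24} and computational quantum one-way functions (QOWFs) in the chain
\[
\text{PRSG}\;\Longrightarrow\;\text{OWSG}\;\Longrightarrow\;\text{computational QOWF}.
\]
The last two notions admit both pure and mixed outputs, and both occur in concrete proposals. Fingerprint states are pure, whereas conjugate coding with hidden bases~\cite{Wie83} and the public keys of Kawachi \emph{et al.}~\cite{KKNY12} are highly mixed.

Several central results, however, concern pure outputs only. Khurana and Tomer~\cite{KT24} showed that a pure OWSG yields a \emph{one-way puzzle}, a hard search problem with classical instances and solutions. It is through such puzzles that Cavalar \emph{et al.}~\cite{Cav25} derive $\mathtt{BQP}\neq\mathtt{PP}$ from pure OWSGs. Can a mixed-state generator always be replaced by a pure one? If not, does it at least give rise to a hard classical search problem?

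The first question was posed by Batra and Jain~\cite{BJ24}. Bene Watts \emph{et al.}~\cite{BW26} recently answered it positively for states of polynomial rank whose nonzero eigenvalues are at least inverse polynomial. They also gave evidence against reductions that use only copies of the state at rank $n^{\log^{1+\epsilon}n}$, and they state the general efficiently verifiable case as open. Their evidence builds on the oracle of Bostanci, Chen and Nehoran~\cite{BCN25}. Like that of Behera \emph{et al.}~\cite{Beh25}, this oracle admits one-way puzzles and removes efficiently verifiable OWSGs, pure or mixed, so it does not distinguish between the two.

The closest work on the second question is by Mantri~\cite{Man26}. He gives a classical oracle without one-way puzzles, relative to which an EFI pair~\cite{BCQ23} (two efficiently preparable states that are statistically far but computationally indistinguishable) resists classical queries followed by one superposition query. EFI pairs are a weaker primitive than OWSGs. Moreover, that argument, like the one-query bound of Lombardi, Ma and Wright~\cite{LMW24}, treats the oracle as an arbitrary function of the secret. Such an approach cannot handle unrestricted superposition queries, because a suitable Boolean oracle implements any unitary to constant error~\cite{OAI26}.

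In this article we answer both questions negatively relative to one classical oracle, with no restriction on superposition queries, and we locate the transition exactly at polynomial rank. Since the oracle is classical, the result also excludes black-box constructions that run the generator coherently, keep its purification, or invert its circuit.

The proof has two ingredients. First, our states are \emph{locked}: a measurement chosen without the secret gives an outcome almost independent of the secret. Second, the oracle inverts classical puzzles using conditional probabilities averaged over a weak resampling of the secret data. Each fixed query is then almost unaffected when the data of one random key are replaced. An attack needs queries that are correlated with these data, and locking prevents the adversary from forming them.

Several of the tools have precedents. Locking was discovered in Refs.~\cite{DHLST04,HLSW04}. Bit-by-bit inversion from conditional probabilities is used in Refs.~\cite{Cav25,Man26}. Recursively defined oracles, analysed by resampling one block of a random function, appear in Refs.~\cite{KQST23,KQT24}, where insensitivity comes from $\mathtt{AC}^0$ lower bounds. Here insensitivity is built into the oracle by averaging, and it is combined with locking to handle a quantum challenge.

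Section~\ref{sec:def} fixes the definitions and states the theorem. The generator is presented in section~\ref{sec:con} and the oracle in section~\ref{sec:oracle}. Section~\ref{sec:attack} gives the attacks, and section~\ref{sec:security} proves security. Related primitives and open problems are discussed in sections~\ref{sec:related} and~\ref{sec:outlook}. Three lemmas are proved in the appendices.

\section{One-way state generators and one-way puzzles}
\label{sec:def}

A classical oracle is a function $O:\{0,1\}^*\to\{0,1\}$, accessed through the gates $\ket{u,e}\mapsto\ket{u,e\oplus O(u)}$. A quantum polynomial-time (QPT) algorithm is a uniform family of polynomial-size circuits built from these gates and a fixed finite universal gate set. As in Refs.~\cite{Nik26,MY24}, adversaries are uniform. The \emph{size} of a circuit is the length of its description, in an encoding that allows padding and in which a circuit of size $s$ has at most $s$ wires and $s$ gates. Logarithms are to base two.

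\begin{definition}[One-way state generator~\cite{MY24}]
An OWSG is a triple of QPT algorithms. $\mathsf{KeyGen}(1^n)$ samples a classical key $x$, $\mathsf{StateGen}(x)$ prepares a state $\rho_x$, and $\Ver(x',\cdot)$ accepts or rejects a state. We require the following.
\begin{enumerate}
\item \textbf{Correctness.} $\Ver(x,\rho_x)$ accepts except with negligible probability.
\item \textbf{One-wayness.} For every polynomial $c(n)$ and every QPT adversary $\mathcal A$, the key $x'\leftarrow\mathcal A(\rho_x^{\otimes c},1^n)$ makes $\Ver(x',\rho_x)$ accept with negligible probability.
\end{enumerate}
The generator has \emph{rank at most $R(n)$} if every $\rho_x$ does. It is \emph{pure} if $R=1$.
\end{definition}

\begin{definition}[One-way puzzle~\cite{KT24}]
A one-way puzzle consists of a QPT sampler of classical pairs $(y,x)$ and a possibly inefficient verifier. The verifier accepts the sampled pair except with negligible probability. Given $y$, no QPT adversary finds an $x'$ for which $(y,x')$ is accepted with non-negligible probability.
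\end{definition}

\begin{theorem}
\label{thm:main}
There is a classical oracle relative to which the following statements hold.
\begin{enumerate}
\item[(i)] For every polynomial-time computable $R(n)=n^{\omega(1)}$ there is an OWSG of rank at most $R(n)$. Polynomially many copies of its output are computationally indistinguishable from the maximally mixed state.
\item[(ii)] For every QPT sampler of classical pairs $(y,x)$ there is a classical probabilistic polynomial-time oracle algorithm $\mathcal B$ such that $(y,\mathcal B(y,1^n))$ and $(y,x)$ have negligible statistical distance. In particular, one-way puzzles do not exist.
\item[(iii)] For every correct generator of polynomially bounded rank, even one with an inefficient verifier, some QPT adversary is accepted with probability at least $1-3/n$ for all large $n$. In particular, pure OWSGs do not exist.
\end{enumerate}
\end{theorem}

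We shall use the hybrid inequality of Bennett \emph{et al.}~\cite{BBBV97}. Let a circuit make $q$ queries, and let the oracles $O$ and $O'$ agree outside a set $S$. Let $p_i$ be the probability that measuring the $i$th query, in the run with $O$, gives an element of $S$. For any common input, the purified final states satisfy $\|\psi-\psi'\|\le2\sum_i\sqrt{p_i}$. If the oracles, the set and the input are random, and $\E p_i\le p$ for all $i$, Minkowski's inequality gives
\begin{equation}
\bigl(\E\|\psi-\psi'\|^2\bigr)^{1/2}\le2q\sqrt p .
\label{eq:hybrid}
\end{equation}
The same quantity bounds the expected statistical distance between the two outputs.

\section{Conjugate coding with a hidden tag}
\label{sec:con}

\subsection{Construction}

Let $m=m(n)\le n$. For $\bm a,\bm b\in\{0,1\}^{5m}$, let $\ket{\bm a}_{\bm b}$ be the product state that encodes $a_i$ in the eigenbasis of the Pauli operator $\hat Z$ if $b_i=0$, and of $\hat X$ if $b_i=1$. A \emph{setting} $w=(\bm b,H,\bm h)$ consists of a basis string, a binary $m\times5m$ matrix and a string $\bm h\in\{0,1\}^m$. It defines the state
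\begin{equation}
\sigma_w=2^{-5m}\sum_{\bm a}\ket{\bm a}_{\bm b}\bra{\bm a}_{\bm b}\otimes\ket{H\bm a+\bm h}\bra{H\bm a+\bm h},
\label{eq:sigma}
\end{equation}
with arithmetic modulo two. Thus random data are sent by conjugate coding, together with a short classical tag.

A \emph{table} is a string $W$ of $2^{2n}$ bits. For $n\ge9$, we cut its first $2^m(5m^2+6m)$ bits into settings $w(\ell)$, one for each label $\ell\in\{0,1\}^m$, and put
\begin{equation}
\rho[W]=2^{-m}\sum_\ell\ket\ell\bra\ell\otimes\sigma_{w(\ell)} .
\end{equation}
This state of $7m$ qubits is maximally mixed on a subspace of dimension $2^{6m}$. We write $\iota$ for the maximally mixed state of all $7m$ qubits.

The oracle will contain an independent uniformly random table $T_x$ for each key $x\in\{0,1\}^n$ and each $n$. The generator is as follows.
\begin{itemize}
\item $\mathsf{KeyGen}$ returns a uniformly random $x\in\{0,1\}^n$.
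\item $\mathsf{StateGen}$ chooses $\ell$ and $\bm a$ at random, reads $w(\ell)$ from $T_x$, and prepares $\rho_x=\rho[T_x]$.
\item $\Ver(x',\cdot)$ measures $\ell$ and reads $(\bm b,H,\bm h)=w(\ell)$ from $T_{x'}$. It measures the data in the bases $\bm b$, obtaining $\bm a$, and accepts if the measured tag is $H\bm a+\bm h$.
\end{itemize}
Only classical queries, single-qubit preparations and single-qubit measurements are needed. Correctness is perfect, while any key accepts $\iota$ with probability $2^{-m}$. For a rank bound $R(n)=n^{\omega(1)}$ we choose $m=\min\{n,\lfloor(\log R)/6\rfloor\}$. The rank is then at most $R$, and $2^{-m}$ is negligible.

\subsection{Locking}

An observer who has a list of $2^n$ candidate tables can identify the correct one by a collective measurement on polynomially many copies. The next lemma shows that a measurement chosen independently of the table reveals almost nothing. It is proved in appendix~\ref{app:lock}.

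\begin{lemma}
\label{lem:lock}
Let $W$ be a uniformly random table. Every POVM $\{E_u\}$ on $c$ copies that does not depend on $W$ satisfies
\begin{equation}
\E_W\,\frac12\sum_u\Bigl|\Tr\bigl[E_u\bigl(\rho[W]^{\otimes c}-\iota^{\otimes c}\bigr)\bigr]\Bigr|\le\lambda:=2c\,2^{-m/2}.
\end{equation}
\end{lemma}

\section{An oracle for classical inversion}
\label{sec:oracle}

\subsection{Definition}

The oracle has to invert samplers that query the oracle themselves, so we organize it in levels $j=0,1,2,\ldots$, with parameters
\begin{equation}
s_j=2^{2^j},\qquad d_j=4^j=(\log s_j)^2,\qquad n_j=2d_j^2 .
\end{equation}
Level $j\ge1$ will treat circuits of size $s_j$, use $d_j$ digits of precision, and protect keys of length at least $n_j$.

Let $T=(T_x)_x$ denote the collection of all tables. A \emph{shift} $Z$ is a collection of the same shape, and $T+Z$ is the bitwise sum modulo two. The distribution $Q_n$ chooses $x\in\{0,1\}^n$ uniformly and returns a shift that is uniformly random at $x$ and zero elsewhere. Adding it resamples the table of one random key.

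The \emph{noise} $\mathcal N_j$ is the following random shift. Independently for each $n$ with $n_j\le n\le s_j$, choose $M_n$ uniformly from $\{0,\ldots,\lceil2^{n/d_j}\rceil-1\}$ and draw $M_n$ independent samples from $Q_n$. Then add all the samples.

For an oracle circuit $C$ with classical output, let $p(v)$ be the probability that its output begins with the string $v$ when the oracle is $O$. Define
\[
g_{C,v}(O)=p(v1)/p(v),
\]
with the value $0$ if $p(v)=0$ or the encoding of $(C,v)$ is invalid.

Finally, each string $u$ has a \emph{seed} $\omega_u\in[0,1)$. We write $\lfloor\omega\rfloor_d$ for the collection of seeds, each rounded down to $d$ binary digits.

\begin{definition}[The oracle]
For arbitrary $T$ and $\omega$, set
\begin{equation}
O[T,\omega](u)=1\iff\omega_u<\mu_u(T,\omega),
\end{equation}
where the \emph{thresholds} $\mu_u$ are defined recursively.
\begin{enumerate}
\item If $u=0xt$ with $|t|=2|x|$, then $\mu_u$ is the bit of $T_x$ at position $t$. Such a string has level $0$, and the oracle simply returns that bit.
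\item A string of level $j\ge1$ has the form $u=1Cvz$ and length $3s_j+1$. Its three blocks of $s_j$ bits encode a circuit $C$, a prefix $v$ of length less than $s_j$, and an arbitrary string $z$. Its threshold is
\begin{equation}
\mu_u(T,\omega)=\E_{Z\sim\mathcal N_j}\;g_{C,v}\bigl(O[T+Z,\lfloor\omega\rfloor_{d_j}]\bigr).
\label{eq:mu}
\end{equation}
\item All other strings have level $0$ and threshold $0$.
\end{enumerate}
\end{definition}

The circuit in Eq.~\eqref{eq:mu} queries only strings of length at most $s_j$. These have level below $j$, so the recursion is well founded. By induction, a threshold of level $j\ge1$ depends only on the tables with $|x|\le s_j$, and on the first $d_j$ digits of the seeds of strings of length at most $s_j$. It does not depend on $z$.

We draw all tables and seeds independently and uniformly, and show that $O=O[T,\omega]$ satisfies Theorem~\ref{thm:main} with probability one.

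\subsection{Insensitivity}

The averaging in Eq.~\eqref{eq:mu} makes every threshold stable, whatever the circuit $C$ computes. This is shown in appendix~\ref{app:stable}.

\begin{lemma}
\label{lem:stable}
For every $T$ and $\omega$, every $u$ of level $j$ and every $n\ge n_j$,
\[
\E_{Z\sim Q_n}\bigl|\mu_u(T+Z,\omega)-\mu_u(T,\omega)\bigr|\le2\cdot2^{-n/(2d_j)} .
\]
\end{lemma}

A small change of a threshold still flips the answer if the seed is very close to it. Such strings are hard to find, because the thresholds ignore the late digits of all seeds. The proof is in appendix~\ref{app:margin}.

\begin{lemma}
\label{lem:margin}
Let a circuit make at most $q\ge1$ queries to $O[T,\omega]$, on an input independent of $(T,\omega)$, and output a string $u$. Suppose that its queries and its output have level at most $J$. Then, for every $\eta>0$,
\[
\Pr\bigl[\,|\omega_u-\mu_u(T,\omega)|\le\eta\,\bigr]\le18q^2\,2^{d_J}\eta .
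\]
\end{lemma}

The following combination of these facts is used for both the attacks and the security proof.

\begin{lemma}
\label{lem:flip}
In the setting of Lemma~\ref{lem:margin}, let $Z$ be a random shift independent of $(T,\omega,u)$. Suppose that, for all fixed $T$, $\omega$ and $u'$ of level at most $J$,
\begin{equation}
\E_Z\bigl|\mu_{u'}(T+Z,\omega)-\mu_{u'}(T,\omega)\bigr|\le\eta^2 .
\label{eq:hyp}
\end{equation}
Let $\omega'$ be either $\omega$, or $\lfloor\omega\rfloor_d$ with $d\ge d_J$ and $2^{-d}\le\eta$. Then
\[
\Pr\bigl[\,O[T+Z,\omega'](u)\ne O[T,\omega](u)\,\bigr]\le40q^2\,2^{d_J}\eta .
\]
\end{lemma}

\begin{proof}
Replacing $\omega$ by $\omega'$ does not change any threshold of level at most $J$, and it moves each seed by at most $\eta$. By Markov's inequality, the shift moves $\mu_u$ by more than $\eta$ with probability at most $\eta$. Otherwise, the answer can change only if $|\omega_u-\mu_u(T,\omega)|\le2\eta$. By Lemma~\ref{lem:margin}, this has probability at most $36q^22^{d_J}\eta$.
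\end{proof}

\section{Inversion of puzzles and low-rank generators}
\label{sec:attack}

\subsection{One-way puzzles}

Let $C$ be the circuit of a QPT sampler at security parameter $n$, with output $y$ followed by $x$. Choose the least $j\ge1$ for which $s_j$ is at least both $n$ and the size of $C$. Since $s_j=s_{j-1}^2$, the number $s_j$ is polynomially bounded in $n$.

The algorithm $\mathcal B$ starts from $v=y$. It chooses $z$ uniformly, queries the level-$j$ string $1Cvz$, and appends the answer to $v$. It repeats this until $|x|$ bits have been appended, and returns these bits. Let $\mathrm{err}(O)$ be the statistical distance between $(y,\mathcal B(y,1^n))$ and $(y,x)$.

\begin{proposition}
\label{prop:invert}
For all sufficiently large $j$, $\E\,\mathrm{err}(O)\le2^{-d_j/4}$.
\end{proposition}

\begin{proof}
We first show that $C$ hardly notices the noise. Let $Z\sim\mathcal N_j$ and $\tilde O=O[T+Z,\lfloor\omega\rfloor_{d_j}]$. The shift $Z$ contains fewer than $2^{n'/d_j}$ samples of $Q_{n'}$ for each $n'\ge n_j$, and none for smaller $n'$. Lemma~\ref{lem:stable} holds for every $T$, so we may apply it to these samples one after another. Since $d_{j-1}=d_j/4$, any threshold of level at most $j-1$ changes on average by at most
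\begin{equation}
\sum_{n'\ge n_j}2^{n'/d_j}\cdot2\cdot2^{-2n'/d_j}\le4d_j\,2^{-n_j/d_j}=4d_j\,2^{-2d_j}.
\end{equation}
Here we used $1-2^{-1/d_j}\ge1/(2d_j)$. Hence Eq.~\eqref{eq:hyp} holds with $J=j-1$ and $\eta=2s_j2^{-d_j}$.

Apply Lemma~\ref{lem:flip} to the circuit that runs $C$ up to one of its queries and measures that query. The oracles $O$ and $\tilde O$ disagree on the outcome with probability at most $80s_j^32^{-3d_j/4}$. By Eq.~\eqref{eq:hybrid}, the statistical distance $\Delta$ between the outputs of $C^O$ and $C^{\tilde O}$ satisfies
\begin{equation}
\E\Delta\le18\,s_j^{5/2}\,2^{-3d_j/8}.
\label{eq:delta}
\end{equation}

Let $p,g$ and $\tilde p,\tilde g$ denote the prefix and next-bit probabilities of $C$ under $O$ and $\tilde O$, respectively. Since $p(v)g(v)=p(v1)$ and $\tilde p(v)\tilde g(v)=\tilde p(v1)$, for each length $i$ we have
\begin{equation}
\sum_{|v|=i}p(v)\,|g(v)-\tilde g(v)|\le\sum_{|v|=i}\bigl(|p(v1)-\tilde p(v1)|+|p(v)-\tilde p(v)|\bigr)\le4\Delta .
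\label{eq:cond}
\end{equation}
The threshold of $1Cvz$ is $\mu(v)=\E_Z\tilde g(v)$.

Let $\nu(v)$ be the fraction of strings $z$ with $O(1Cvz)=1$. The quantities $p$ and $\mu$ are independent of the level-$j$ seeds. Over those seeds, $\nu(v)$ is an average of $2^{s_j}$ independent bits of mean $\mu(v)$, so $\E|\nu(v)-\mu(v)|\le2^{-s_j/2}$.

Now couple the sampler and $\mathcal B$ bit by bit. Summing the probabilities of a first disagreement gives
\[
\mathrm{err}(O)\le\sum_{i=|y|}^{|y|+|x|-1}\;\sum_{|v|=i}p(v)\,|\nu(v)-g(v)| .
\]
There are at most $s_j$ values of $i$. Equations~\eqref{eq:delta} and~\eqref{eq:cond} therefore yield
\[
\E\,\mathrm{err}(O)\le s_j\bigl(2^{-s_j/2}+72\,s_j^{5/2}\,2^{-3d_j/8}\bigr).
\]
As $s_j=2^{\sqrt{d_j}}$, this is at most $2^{-d_j/4}$ for large $j$.
\end{proof}

We have $d_j\ge(\log n)^2$. By Markov's inequality and the Borel--Cantelli lemma, almost every oracle satisfies $\mathrm{err}(O)\le n^22^{-(\log n)^2/4}$ for all large $n$. There are countably many QPT samplers, so almost every oracle does so for all of them. A verifier that accepts honest pairs then also accepts the pairs produced by $\mathcal B$, except with negligible probability. This proves Theorem~\ref{thm:main}(ii).

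\subsection{Generators of polynomial rank}

Part (iii) follows from part (ii) by the classical-shadow argument of Ref.~\cite{KT24}, which we give for polynomial rank. We need the following theorem of Huang, Kueng and Preskill~\cite{HKP20}. Let $A_1,\ldots,A_K$ be Hermitian operators with $\Tr A_k^2\le1$. Measure $O(\epsilon^{-2}\log(K/\delta))$ copies of a state $\rho$ in independent uniformly random Clifford bases. Except with probability $\delta$, estimates computed from the record are within $\epsilon$ of all the values $\Tr(A_k\rho)$. The bases can be sampled and implemented efficiently.

Consider a correct generator of rank at most $R=\mathrm{poly}(n)$. Take the operators $A_k$ to be the states $\rho_{x''}$ for all strings $x''$ of the key length, and put $\epsilon=1/(2Rn^2)$ and $\delta=2^{-n}$. Polynomially many copies suffice. Define a QPT sampler that draws a key $x$, measures the copies of $\rho_x$, and outputs the record $y$ followed by $x$.

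Call $(y,x)$ \emph{good} if two conditions hold. All estimates from $y$ are $\epsilon$-accurate for $\rho_x$, and $\Ver(x,\rho_x)$ accepts with probability at least $1-1/n$. The sampled pair is good except with negligible probability.

The adversary obtains $y$ from its copies and returns $x'=\mathcal B(y,1^n)$. By part (ii), $(y,x')$ is also good except with negligible probability. If both pairs are good, then $|\Tr[\rho_{x''}(\rho_x-\rho_{x'})]|\le2\epsilon$ for every $x''$. Taking $x''=x$ and $x''=x'$ gives $\|\rho_x-\rho_{x'}\|_2^2\le4\epsilon$. The difference has rank at most $2R$, so
\[
\tfrac12\|\rho_x-\rho_{x'}\|_1\le\sqrt{2R\epsilon}=1/n .
\]
Thus $\Ver(x',\rho_x)$ accepts with probability at least $1-2/n$ whenever both pairs are good, which proves part (iii). The proof also covers outputs that are only negligibly close to states of rank $R$, since the bounds then change negligibly.

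\section{Indistinguishability and one-wayness of the construction}
\label{sec:security}

We return to the generator of section~\ref{sec:con}. For a distinguisher $\mathcal D$, define the signed advantage
\[
\gamma(O)=\Pr_x\bigl[\mathcal D^O(\rho_x^{\otimes c})=1\bigr]-\Pr\bigl[\mathcal D^O(\iota^{\otimes c})=1\bigr].
\]

\begin{proposition}
\label{prop:secure}
Let $\mathcal D$ have size at most $q\ge2$, and put $L=(\log q)^2$. If $n\ge\max\{9,2L^2\}$, then
\begin{equation}
\bigl|\E\,\gamma(O)\bigr|\le\lambda+2q\sqrt{\lambda+80q^2\,2^{L-n/(4L)}},\qquad\lambda=2c\,2^{-m/2}.
\label{eq:secure}
\end{equation}
\end{proposition}

\begin{proof}
Choose a key $x$ and a table $W$ uniformly, independently of each other and of $(T,\omega)$. Let $Z$ be the shift that equals $T_x+W$ at $x$ and vanishes elsewhere, so that $(T+Z)_x=W$. We compare three experiments:
\[
\begin{array}{lll}
\text{(A)}&\text{oracle }O[T+Z,\omega],&\text{input }\rho[W]^{\otimes c};\\
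\text{(B)}&\text{oracle }O[T,\omega],&\text{input }\rho[W]^{\otimes c};\\
\text{(C)}&\text{oracle }O[T,\omega],&\text{input }\iota^{\otimes c}.
\end{array}
\]
The triple $(T+Z,\omega,x)$ has the same distribution as $(T,\omega,x)$. Hence $\E\gamma(O)$ is the difference between the acceptance probabilities in (A) and (C). For fixed $(T,\omega)$, the distinguisher in (B) and (C) performs a POVM independent of $W$. By Lemma~\ref{lem:lock}, these two acceptance probabilities differ by at most $\lambda$.

It remains to compare (A) with (B). Let $S$ be the set on which their oracles disagree, and let $u$ be the result of measuring the $i$th query.

Consider first experiment (C). There, $Z$ has distribution $Q_n$ and is independent of $(T,\omega,u)$. Every query has length at most $q$, so its level $j$ satisfies $d_j\le L$ and $n_j\le n$. Let $J$ be the largest level with $d_J\le L$. Lemma~\ref{lem:stable} gives Eq.~\eqref{eq:hyp} with $\eta=2\cdot2^{-n/(4L)}$. Lemma~\ref{lem:flip}, with $\omega'=\omega$, then gives
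\[
\Pr_{\rm (C)}[u\in S]\le80q^2\,2^{L-n/(4L)} .
\]

For fixed $(T,\omega,x)$, running up to the $i$th query and measuring it is again a POVM independent of $W$. The set $S$ does depend on $W$. However, Lemma~\ref{lem:lock} bounds the statistical distance \emph{inside} the expectation over $W$, so it applies to such events too. Therefore
\[
\Pr_{\rm (B)}[u\in S]\le\lambda+80q^2\,2^{L-n/(4L)} .
\]
This holds for every $i$. Equation~\eqref{eq:hybrid}, with (B) as the reference run, completes the proof.
\end{proof}

For polynomial $q$ and $c$, and $m=\omega(\log n)$, the right-hand side of Eq.~\eqref{eq:secure} is negligible. To fix the oracle we must control $|\gamma(O)|$, and for this we use a standard device~\cite{BG11}.

Define $\mathcal D'$ as follows. It runs $\mathcal D$ on $c$ copies generated from a fresh key of its own, then on $\iota^{\otimes c}$, and then on its challenge. Call the resulting bits $e_1,e_0,e$. It outputs $1$ with probability $[1+(e_1-e_0)e]/2$. For every fixed oracle, the signed advantage of $\mathcal D'$ equals $\gamma(O)^2/2$. Proposition~\ref{prop:secure} thus shows that $\E\gamma(O)^2$ is negligible.

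By Markov's inequality and the Borel--Cantelli lemma, almost every oracle has $\gamma(O)^2\le n^2\,\E\gamma^2$ for all large $n$. There are countably many QPT distinguishers, polynomials $c$ and computable bounds $R$. Indistinguishability therefore holds for all of them, for almost every oracle.

One-wayness now follows as for the verifiable pseudorandom density matrices of Haug \emph{et al.}~\cite{Haug25}. Given $c+1$ copies of a state, run an adversary on the first $c$ and test its key on the last with $\Ver$. For $\rho_x^{\otimes(c+1)}$, this distinguisher accepts with the adversary's success probability. For $\iota^{\otimes(c+1)}$, it accepts with probability at most $2^{-m}$. The success probability is thus negligible, which proves part (i). Since parts (i)--(iii) each hold for almost every oracle, Theorem~\ref{thm:main} follows. \qed

\section{Relationships to other primitives}
\label{sec:related}

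Table~\ref{tab:primitives} lists the status of several primitives relative to the oracle. The entry for PRSGs follows from part (iii), because a PRSG with $\omega(\log n)$ output qubits is a pure OWSG by the black-box argument of Ref.~\cite{Cav25}. The remaining entries are justified below.

\begin{table}[ht]
\centering
\caption{Primitives relative to the oracle of Theorem~\ref{thm:main}.}
\label{tab:primitives}
\medskip
\begin{tabular}{lc}
\hline
\textbf{Primitive}&\textbf{Exists}\\
\hline
One-way puzzle, and hence one-way function&no\\
PRSG with $\omega(\log n)$ output qubits&no\\
OWSG, pure or of polynomial rank&no\\
OWSG of superpolynomial rank&yes\\
Computational QOWF with mixed outputs&yes\\
Public-key encryption with mixed quantum keys&yes\\
EFI pair&yes\\
\hline
\end{tabular}
\end{table}

\emph{Computational QOWFs.} The map $x\mapsto\rho_x$ is one-way for both recovery objectives of Ref.~\cite{Nik26}, with polynomially many copies. Indeed, $\Ver(x',\cdot)$ accepts $\rho_{x'}$ with certainty. By monotonicity of the fidelity, it accepts $\rho_x$ with probability at least $F(\rho_x,\rho_{x'})$. Recovering $x$, or any label above a constant fidelity threshold, would therefore violate one-wayness.

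\emph{Public-key encryption.} As in the model of Kawachi \emph{et al.}~\cite{KKNY12}, let $x$ be the private key and distribute copies of $\rho_x$. The sender returns a copy to encrypt $0$ and replaces it by $\iota$ to encrypt $1$. The receiver decrypts with $\Ver$, erring with probability at most $2^{-m}$. An eavesdropper holds either $\rho_x^{\otimes(c+1)}$ or $\rho_x^{\otimes c}\otimes\iota$, and both are indistinguishable from $\iota^{\otimes(c+1)}$.

\emph{EFI pairs.} For $c=\lceil2n/m\rceil$, the state $\E_x\rho_x^{\otimes c}$ has rank at most $2^{n+6mc}$ in dimension $2^{7mc}$. Its trace distance from $\iota^{\otimes c}$ is thus at least $1-2^{-n}$, so the two states form an EFI pair.

\medskip
\noindent$\bullet$ \textbf{\emph{Remark 1.}} Preparing $\ell$ and $\bm a$ in superposition gives an efficient purification of $\rho_x$. This pure family can be inverted, by part (iii). The one-wayness of our generator therefore depends on withholding the purifying system.

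\medskip
\noindent$\bullet$ \textbf{\emph{Remark 2.}} Our states have flat spectra and arbitrarily slowly growing superpolynomial rank. The rank condition in the reduction of Ref.~\cite{BW26} is therefore optimal for relativizing constructions. Together with the unitary oracles of Refs.~\cite{BCN25,Beh25}, our theorem also shows that OWSGs and one-way puzzles are separated in both directions.

\section{Conclusions and Outlook}
\label{sec:outlook}

We have shown that efficiently verifiable one-wayness of mixed states can exist without pure-state one-wayness, and without any hard classical puzzle. The separating scheme uses only the states and measurements of conjugate coding. The result is an oracle separation: it excludes relativizing implications, and does not establish the existence of OWSGs without an oracle.

Several questions remain.
\begin{itemize}
\item Our security proof concerns uniform adversaries. Does it extend to classical or quantum advice that depends on the oracle?
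\item Do mixed-state OWSGs imply $\mathtt{BQP}\ne\mathtt{PP}$? The known route through one-way puzzles has no relativizing extension to mixed states. Our oracle provides only averaged probabilities, however, and we do not claim that it collapses these two classes.
\item Can the tag be replaced by an efficiently decodable one that tolerates constant loss and noise, while preserving Lemma~\ref{lem:lock}?
\end{itemize}

\appendix

\section{Proof of the locking bound}
\label{app:lock}

We prove Lemma~\ref{lem:lock} by a second-moment calculation with the swap operator, of the kind used in lower bounds for learning Pauli observables~\cite{CCHL21}. We may assume $c\le2^{m/2}$, since the bound is otherwise trivial.

Both $\rho[W]^{\otimes c}$ and $\iota^{\otimes c}$ are uniform mixtures over the labels $\ell_1,\ldots,\ell_c$. Two labels coincide with probability at most $c^22^{-m}\le c2^{-m/2}$. By the triangle inequality, it suffices to bound the contribution of any fixed distinct labels by $c2^{-m/2}$. Their settings $w_i=(\bm b_i,H_i,\bm h_i)$ are independent and uniform.

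Refining a POVM cannot decrease statistical distance. We may thus take a POVM $\{\beta_\phi\ket\phi\bra\phi\}$ on the remaining registers, with unit vectors $\phi$ and $\sum_\phi\beta_\phi=D:=2^{6mc}$. The statistical distance is then
\begin{equation}
\frac12\sum_\phi\frac{\beta_\phi}{D}\,|r_\phi-1|,\qquad r_\phi=D\,\bra\phi\sigma_{w_1}\otimes\cdots\otimes\sigma_{w_c}\ket\phi .
\label{eq:tv}
\end{equation}

Expanding the tag constraint of Eq.~\eqref{eq:sigma} in characters gives
\[
2^{6m}\sigma_w=\sum_{\bm\alpha\in\{0,1\}^m}(-1)^{\bm\alpha\cdot\bm h}\,P(\bm b,H^{\mathsf T}\bm\alpha)\otimes\hat Z^{\bm\alpha}.
\]
Here $P(\bm b,\bm\xi)$ acts on qubit $k$ as the identity if $\xi_k=0$. If $\xi_k=1$, it acts as $\hat Z$ for $b_k=0$ and as $\hat X$ for $b_k=1$. The term $\bm\alpha=0$ is the identity. Averaging over the $\bm h_i$ removes all cross terms, so
\begin{equation}
\E(r_\phi-1)^2=\sum_{(\bm\alpha_1,\ldots,\bm\alpha_c)\ne0}\E\,\bra\phi\bigotimes_{i=1}^c\Bigl[P(\bm b_i,H_i^{\mathsf T}\bm\alpha_i)\otimes\hat Z^{\bm\alpha_i}\Bigr]\ket\phi^2 .
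\label{eq:second}
\end{equation}

Consider a term in which exactly $k$ of the $\bm\alpha_i$ are nonzero. For these indices, $H_i^{\mathsf T}\bm\alpha_i$ is uniform. The operator therefore has the form $P\otimes V$, where $V$ is a fixed Hermitian unitary and $P$ acts on $N=5mk$ qubits. The factors of $P$ are independently $\mathbb I,\hat X,\hat Z$ with probabilities $\frac12,\frac14,\frac14$.

Every $\bra\phi P\otimes V\ket\phi^2$ is nonnegative. We may therefore add the strings containing $\hat Y$, with weight $\frac14$ per such factor, and obtain
\[
\E\,\bra\phi P\otimes V\ket\phi^2\le\bra{\phi\phi}\,G^{\otimes N}\otimes V\otimes V\,\ket{\phi\phi},
\]
where $G$ acts on corresponding qubits of the two copies as
\[
G=\tfrac12\mathbb I+\tfrac14\bigl(\hat X\otimes\hat X+\hat Y\otimes\hat Y+\hat Z\otimes\hat Z\bigr)=\tfrac14\mathbb I+\tfrac12\mathrm{SWAP}.
\]
Since $\|G\|=3/4$, the term is at most $(3/4)^{5mk}\le4^{-mk}$. Summing in Eq.~\eqref{eq:second},
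\[
\E(r_\phi-1)^2\le\sum_{k=1}^c\binom ck2^{mk}4^{-mk}=(1+2^{-m})^c-1\le2c\,2^{-m}.
\]
By the Cauchy--Schwarz inequality, the expectation of~\eqref{eq:tv} is at most $\frac12\sqrt{2c2^{-m}}\le c2^{-m/2}$. \qed

\section{Stability of the thresholds}
\label{app:stable}

We prove Lemma~\ref{lem:stable}. A threshold of level $0$ changes only if the shift selects the key named in $u$, which has probability at most $2^{-n}$. A threshold of level $j\ge1$ does not change at all if $n>s_j$.

Suppose now that $n_j\le n\le s_j$, and fix $\omega$. Let $f(T)\in[0,1]$ be the expression in Eq.~\eqref{eq:mu} with the samples of $Q_n$ omitted from the noise. Define $(Af)(T)=\E_{Z\sim Q_n}f(T+Z)$ and $\tau=\lceil2^{n/d_j}\rceil$. Because shifts commute,
\[
\mu_u=\frac1\tau\sum_{M=0}^{\tau-1}A^Mf .
\]

Fix $T$ and $M$, and let $Z_0,\ldots,Z_M$ be independent samples of $Q_n$. Put $\Phi=f(T+Z_0+\cdots+Z_M)$ and
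\[
\Phi_i=\E[\Phi\mid Z_i]-\E\Phi=(A^Mf)(T+Z_i)-(A^{M+1}f)(T).
\]
The $\Phi_i$ are independent and identically distributed, have mean zero, and satisfy $\E[(\Phi-\E\Phi)\Phi_i]=\E\Phi_i^2$. Bessel's inequality gives $(M+1)\E\Phi_0^2\le\mathrm{Var}\,\Phi\le1/4$. Consequently,
\[
\E_Z\bigl|\mu_u(T+Z)-(A\mu_u)(T)\bigr|\le\frac1\tau\sum_{M=0}^{\tau-1}\frac1{2\sqrt{M+1}}\le\frac1{\sqrt\tau}.
\]
Moreover, $A\mu_u-\mu_u=(A^\tau f-f)/\tau$ has absolute value at most $1/\tau$. The sum of the two bounds is at most $2/\sqrt\tau\le2\cdot2^{-n/(2d_j)}$. \qed

\section{Seeds close to their thresholds}
\label{app:margin}

We prove Lemma~\ref{lem:margin}. Condition on $T$ and on $\lfloor\omega\rfloor_{d_J}$. This fixes every threshold of level at most $J$, while the seeds remain independent and uniform on intervals of length $2^{-d_J}$.

Let $S$ be the set of strings $u$ of level at most $J$ with $|\omega_u-\mu_u|\le\eta$. Each string belongs to $S$ with probability at most $\delta=2^{d_J+1}\eta$. We may assume $\delta<1$, since the claim is otherwise trivial.

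Define an auxiliary oracle $O^*$ on these levels. For $u\notin S$, let $O^*(u)=O(u)$. For $u\in S$, draw $O^*(u)$ afresh from the distribution of $O(u)$ conditioned on $u\notin S$. For each $u$, the bit $O^*(u)$ is independent of the event $u\in S$, and different strings are treated independently. Hence $O^*$ is independent of $S$.

In the run with $O^*$, each measured query, and also the output, therefore lies in $S$ with probability at most $\delta$. Let $\psi^*$ and $\psi$ be the purified final states under $O^*$ and $O$, and let $\Pi_S$ project onto outputs in $S$. The oracles agree outside $S$, so Eq.~\eqref{eq:hybrid} gives
\[
\bigl(\E\|\Pi_S\psi\|^2\bigr)^{1/2}\le\bigl(\E\|\Pi_S\psi^*\|^2\bigr)^{1/2}+\bigl(\E\|\psi-\psi^*\|^2\bigr)^{1/2}\le(2q+1)\sqrt\delta .
\]
The required probability is thus at most $(2q+1)^2\delta\le18q^22^{d_J}\eta$. Averaging over the conditioning completes the proof. \qed

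\end{document}
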